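\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\ab}{{\alpha,\beta}}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator*{\osc}{osc}

\title{On the H\"older regularity of solutions of nonlocal Isaacs equations with singular L\'evy measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study interior regularity for nonlocal Isaacs equations of order $\sigma\in(0,2)$ under the sole ellipticity assumption that the Fourier symbols are comparable to $|\xi|^\sigma$. The L\'evy measures may be carried by lines or be purely atomic, and they may change arbitrarily with the controls. For coefficients that are H\"older continuous in $x$, we prove that solutions are in $C^\gamma$ for all $\gamma<\sigma/2$, with estimates that stay bounded as $\sigma\to2$. For stable measures with arbitrary spectral part we reach all $\gamma\le\sigma$ with $\gamma<1$, which is optimal when $\sigma<1$. We also show that the Krylov--Safonov estimate is false in the general class: with measurable coefficients there is no modulus of continuity at all, in any dimension and for any order.
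\end{abstract}

\section{Introduction}

This paper is about interior H\"older estimates for the nonlocal Isaacs equation
\begin{equation}\label{eq:main}
\inf_{\alpha\in\mathcal A}\sup_{\beta\in\mathcal B}\Big\{L^{\ab}[u](x)+f^{\ab}(x)\Big\}=0\qquad\text{in } B_1\subset\R^d,
\end{equation}
where
\begin{equation}\label{eq:L}
L^{\ab}[u](x):=\int_{\R^m\setminus\{0\}}\delta^2u\big(x,\eta^{\ab}(x,z)\big)\,\nu^{\ab}(dz),\qquad
\delta^2u(x,w):=u(x+w)+u(x-w)-2u(x).
\end{equation}
The functions $f^{\ab}$ are uniformly bounded, and the jump amplitudes $\eta^{\ab}$ are H\"older continuous in $x$. The L\'evy measures $\nu^{\ab}$ satisfy only the two moment bounds \ref{A1} and \ref{A2} of Section \ref{sec:prelim}. When $\eta^{\ab}(x,z)=z$, these bounds say that the symbol of $-L^{\ab}$ is comparable to $|\xi|^\sigma$. No density is assumed, and different measures may be mutually singular.

Equations like \eqref{eq:main} describe the values of zero-sum games driven by jump processes \cite{B12}. Singular measures appear as soon as the noise has independent components. A model case is
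\begin{equation}\label{eq:model}
\inf_\alpha\sup_\beta\Big\{-\sum_{i=1}^d\big(-\partial^2_{e_i^{\ab}}\big)^{\sigma/2}u+f^{\ab}\Big\}=0,
\end{equation}
where the players choose an orthonormal frame $(e_1^{\ab},\dots,e_d^{\ab})$. Our main estimates have the form
\begin{equation}\label{eq:est}
[u]_{C^\gamma(B_{1/2})}\le C\Big(\|u\|_{L^\infty(\R^d)}+\sup_{\ab}\|f^{\ab}\|_{L^\infty}\Big)
\quad\text{for}\quad
\begin{cases}
\gamma<\frac\sigma2&\text{in general},\\
\gamma\le\sigma,\ \gamma<1&\text{for stable measures}.
\end{cases}
\end{equation}
The second case includes \eqref{eq:model}. See Section \ref{sec:main} for the full statements.

For kernels comparable to that of the fractional Laplacian, H\"older estimates with measurable coefficients are due to Bass and Levin \cite{BL}, Silvestre \cite{S06}, and Caffarelli and Silvestre \cite{CS}. The lower bound on the kernel was later restricted to cones \cite{BCF,KRS}, and then by Schwab and Silvestre \cite{SS} to a fixed proportion of each annulus. These arguments need the jumps to see sets of positive Lebesgue measure, and they do not apply to \eqref{eq:model}.

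A second approach is the method of Ishii and Lions \cite{IL}, adapted to nonlocal equations by Barles, Chasseigne and Imbert \cite{BCI}. It uses the concavity of $|x-y|^\gamma$ in a cone around $x-y$, so it needs mass in such cones. The half-angle of the cone is less than $\pi/4$, and already in the plane a frame can avoid it. Diffusions acting on fixed groups of variables are treated in \cite{BCCI}, but there the splitting does not change with the controls.

For \emph{linear} equations, singular measures are well understood. We refer to Bass and Chen \cite{BC}, Ros-Oton and Serra \cite{RS}, and Fern\'andez-Real and Ros-Oton \cite{FR,FR2}. The proofs use the heat kernel or the Fourier transform of a frozen operator. The nonlinear regularity theory in \cite[Chapter 3]{FR} requires pointwise bounds on the kernels. To the best of our knowledge, two basic questions have remained open for the general class. Do solutions of \eqref{eq:main} satisfy an interior H\"older estimate, at least in the translation invariant case? Does a Krylov--Safonov estimate hold for measurable coefficients? We show that the answers are yes and no.

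Our starting point is the paper \cite{BCJ} of Biswas, Chowdhury and Jakobsen on error estimates for numerical schemes. They observed that below order two, non-convex equations can be treated quantitatively by the doubling of variables technique for first order equations. One lets both variables jump, writes down the maximum point inequality, and integrates it against the L\'evy measure (see also \cite{JK,BI} for the comparison theory). This step uses neither convexity nor a density. Can it also give regularity, when the measures have no common geometry? We show that it can. The integration bounds a nonnegative quantity from above, and we arrange for ellipticity to bound the same quantity from below.

For general measures this quantity comes from a small term $\kappa u(x)^2$ added to the doubled function. The device is Bernstein's. It was used for nonlocal operators with regular kernels in \cite{CDV,RTW}, and its role here resembles coupling by change of measure \cite{ATW}. For stable measures we instead pair different jumps of the two variables along a long cycle. Pairing jumps is the idea behind \cite{BCI,GMS}, and cycles are familiar from optimal transport. The contributions of the paper are:
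\begin{enumerate}
\item A H\"older estimate and a Liouville theorem for Isaacs equations with arbitrary symmetric L\'evy measures that are elliptic of order $\sigma$.
\item The optimal exponent for stable measures with arbitrary spectral part when $\sigma<1$, and all exponents below $1$ when $\sigma\ge1$.
\item A counterexample to the Krylov--Safonov estimate in the general class, for all $d\ge1$ and $\sigma\in(0,2)$.
\end{enumerate}

Section \ref{sec:prelim} contains the assumptions, the notion of solution and two elementary lemmas. The regularity theorems are stated in Section \ref{sec:main} and proved in Section \ref{sec:proof}. The counterexample is built in Section \ref{sec:counter}.

\section{Preliminaries}\label{sec:prelim}

We write $B_r(x)$ for open balls, $B_r=B_r(0)$, $\|u\|_0=\sup_{\R^d}|u|$ and $\jp x=(1+|x|^2)^{1/2}$. The control sets $\mathcal A,\mathcal B$ are arbitrary nonempty sets, and
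\[
\I[u]:=\inf_\alpha\sup_\beta L^{\ab}[u].
\]
Fix $\sigma\in(0,2)$, $0<\lambda\le\Lambda$ and an open set $\Omega\subset\R^d$. The following conditions are required for all $\alpha,\beta$.

\begin{enumerate}[label=(A.\arabic*)]
\item\label{A1} $\nu^{\ab}$ is a nonnegative Borel measure on $\R^m\setminus\{0\}$, and
\[
\int\min(r^2,|z|^2)\,\nu^{\ab}(dz)\le\Lambda r^{2-\sigma}\qquad\text{for all } r>0.
\]
\item\label{A2} For $x\in\Omega$, the map $\eta^{\ab}(x,\cdot):\R^m\to\R^d$ is Borel, $|\eta^{\ab}(x,z)|\le|z|$, and
\[
\int_{|z|\le r}\big(e\cdot\eta^{\ab}(x,z)\big)^2\,\nu^{\ab}(dz)\ge\lambda r^{2-\sigma}\qquad\text{for all } r>0,\ |e|=1.
\]
\item\label{A3} There are $\theta\in(0,\frac12]$ and $H\ge0$ such that for $x,y\in\Omega$ and $z\in\R^m$,
\[
|\eta^{\ab}(x,z)-\eta^{\ab}(y,z)|\le H|x-y|^\theta|z|.
\]
\end{enumerate}
One of our results also uses homogeneity.
\begin{enumerate}[label=(A.\arabic*),resume]
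\item\label{A4} $\eta^{\ab}(x,tz)=t\,\eta^{\ab}(x,z)$ for $t>0$. In polar coordinates $z=t\xi$, we have $\nu^{\ab}(dz)=t^{-1-\sigma}dt\,\mu^{\ab}(d\xi)$ for some measure $\mu^{\ab}$ on the unit sphere $S\subset\R^m$.
\end{enumerate}

\begin{rem}
(a) The translation invariant case is $m=d$ and $\eta^{\ab}(x,z)=z$. Up to the values of the constants, \ref{A1} and \ref{A2} then define the general class of elliptic operators in \cite[Chapter 2]{FR}. It contains all nondegenerate symmetric stable operators. It also contains atomic examples such as $\sum_{k\in\Z}\sum_{i=1}^d2^{k\sigma}\delta^2u(x,2^{-k}e_{k,i})$, with a different orthonormal frame $(e_{k,i})_i$ for each $k$.

\smallskip\noindent
(b) The restriction $\theta\le\frac12$ is only for convenience. On a bounded set, it is implied by H\"older continuity with a larger exponent.
\end{rem}

For $\epsilon>0$ we split $L^{\ab}$ into
\[
L^{\ab}_\epsilon[\phi](x):=\int_{|z|\le\epsilon}\delta^2\phi\big(x,\eta^{\ab}(x,z)\big)\nu^{\ab}(dz),\qquad
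L^{\ab,\epsilon}[u](x):=\int_{|z|>\epsilon}\delta^2u\big(x,\eta^{\ab}(x,z)\big)\nu^{\ab}(dz).
\]

\begin{defi}\label{def}
Let $u:\R^d\to\R$ be Borel, continuous in $\Omega$, and bounded by $C\jp x^p$ for some $p<\sigma$.

\smallskip\noindent
(i) We say that $\I[u]\ge-K_0$ in $\Omega$ if
\[
\inf_\alpha\sup_\beta\Big\{L^{\ab}_\epsilon[\phi](x)+L^{\ab,\epsilon}[u](x)\Big\}\ge-K_0
\]
whenever $\bar B_\epsilon(x)\subset\Omega$, $\phi\in C^2(\bar B_\epsilon(x))$, and $u-\phi$ attains its maximum over $\bar B_\epsilon(x)$ at $x$.

\smallskip\noindent
(ii) We say that $\I[u]\le K_0$ in $\Omega$ if the same expression is at most $K_0$ at minimum points.

\smallskip\noindent
(iii) We write $|\I[u]|\le K_0$ if both (i) and (ii) hold.
\end{defi}

These are the usual viscosity inequalities, cf.\ \cite{BI,BCJ,CS}. A viscosity solution of \eqref{eq:main} with $|f^{\ab}|\le K_0$ satisfies $|\I[u]|\le K_0$, and we use nothing else about the equation.

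\begin{lem}\label{lem:omega}
Let $0<p'\le p<2$ and $\omega_p(t):=\min(t^2,t^p)$.

\smallskip\noindent
(a) For $D,y,w\in\R^d$ with $D\ne0$,
\[
\delta^2|\cdot|^{p'}(D,w)\le2|D|^{p'}\omega_p\Big(\frac{|w|}{|D|}\Big)\qquad\text{and}\qquad\delta^2\jp\cdot^p(y,w)\le2\omega_p(|w|).
\]
(b) If \ref{A1} holds, $p<\sigma$ and $b\ge0$, then
\[
\int\omega_p(b|z|)\,\nu^{\ab}(dz)\le C_p\,b^\sigma,\qquad\text{where } C_p:=\Lambda\Big(1+\frac\sigma{\sigma-p}\Big).
\]
\end{lem}

\begin{proof}
(a) The mean of $|D+w|^2$ and $|D-w|^2$ is $|D|^2+|w|^2$, and $t\mapsto t^{p'/2}$ is concave. Hence
\[
\delta^2|\cdot|^{p'}(D,w)\le2|D|^{p'}\Big[\big(1+|w|^2/|D|^2\big)^{p'/2}-1\Big],
\]
and $(1+t^2)^{p'/2}-1\le(1+t^2)^{p/2}-1\le\omega_p(t)$. In the same way,
\[
\delta^2\jp\cdot^p(y,w)\le2\big[(\jp y^2+|w|^2)^{p/2}-\jp y^p\big].
\]
By concavity, the right hand side is largest at $y=0$.

(b) By \ref{A1}, $\nu^{\ab}(|z|>r)\le\Lambda r^{-\sigma}$. Integrating this bound gives $\int_{|z|>r}|z|^p\nu^{\ab}(dz)\le\frac{\Lambda\sigma}{\sigma-p}r^{p-\sigma}$. For $b>0$, split the integral at $|z|=1/b$ and use \ref{A1} on the inner part.
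\end{proof}

The next lemma selects one pair of controls that works at two points at once.

\begin{lem}\label{lem:select}
Assume \ref{A1}, \ref{A2} and $|\I[u]|\le K_0$ in $\Omega$. Suppose that $u$ is touched locally by $C^2$ functions from above at $x_0\in\Omega$ and from below at $y_0\in\Omega$. Then for every small $\epsilon>0$ there is a pair $(\alpha,\beta)$ such that
\[
L^{\ab,\epsilon}[u](x_0)\ge-K_0-o_\epsilon(1)\qquad\text{and}\qquad L^{\ab,\epsilon}[u](y_0)\le K_0+o_\epsilon(1),
\]
where $o_\epsilon(1)\to0$ as $\epsilon\to0$.
\end{lem}

\begin{proof}
For both test functions, $|L^{\ab}_\epsilon[\phi]|\le C\epsilon^{2-\sigma}$ uniformly in $\alpha,\beta$, by \ref{A1}. First choose $\alpha$ so that the supremum over $\beta$ at $y_0$ is at most $K_0+\epsilon$. For this $\alpha$, the supremum over $\beta$ at $x_0$ is at least $-K_0$. Choose $\beta$ so that the value at $x_0$ is at least $-K_0-\epsilon$.
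\end{proof}

\section{The main results: H\"older estimates for singular measures}\label{sec:main}

We have one theorem for general measures, and a sharper one for stable measures.

\begin{thm}[General case]\label{thm1}
Let $0<\gamma<\frac\sigma2$.

\smallskip\noindent
(a) Assume \ref{A1}--\ref{A3} with $\Omega=B_1$. If $u$ is bounded and $|\I[u]|\le K_0$ in $B_1$, then
\begin{equation}\label{eq:holder}
|u(x)-u(y)|\le C\big(\|u\|_0+K_0\big)|x-y|^\gamma\qquad\text{for all } x,y\in B_{1/2}.
\end{equation}
The constant $C$ depends only on $\lambda,\Lambda,\theta,H$ and a positive lower bound for $\frac\sigma2-\gamma$.

\smallskip\noindent
(b) Assume \ref{A1}--\ref{A3} with $\Omega=\R^d$ and $H=0$. If $\I[u]=0$ in $\R^d$ and $|u(x)|\le C\jp x^\gamma$, then $u$ is constant.
\end{thm}

\begin{rem}
Assumptions \ref{A1} and \ref{A2} accommodate the usual factor $2-\sigma$ in the kernels. The estimate is therefore uniform as $\sigma\to2$ for every fixed $\gamma<1$. It depends on the dimension only through $\lambda$ and $\Lambda$.
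\end{rem}

\begin{thm}[Stable case]\label{thm2}
Assume \ref{A1}--\ref{A4} with $\Omega=B_1$, and let $0<\gamma\le\sigma$ with $\gamma<1$. If $u$ is bounded and $|\I[u]|\le K_0$ in $B_1$, then \eqref{eq:holder} holds with a constant depending only on $\sigma,\gamma,\lambda,\Lambda,\theta,H$.
\end{thm}

\begin{rem}
(a) For $\sigma<1$ we may take $\gamma=\sigma$, and this is optimal. Indeed, the functions $k^{-\sigma}\cos(kx_1)$ have uniformly bounded fractional Laplacians, but are unbounded in $C^\gamma$ for $\gamma>\sigma$.

\smallskip\noindent
(b) We do not know if the threshold $\frac\sigma2$ in Theorem \ref{thm1} is optimal, and we prove no $C^{1,\gamma}$ estimate. For regular kernels, such estimates come from applying the Krylov--Safonov theorem to difference quotients. Section \ref{sec:counter} shows that this theorem is false in the general class.

\smallskip\noindent
(c) Theorem \ref{thm1} concerns Isaacs equations with uniformly bounded costs $f^{\ab}$. We make no claim about operators whose inf-sup representation needs unbounded costs.
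\end{rem}

\section{Proof of the main results -- Theorems \ref{thm1} and \ref{thm2}}\label{sec:proof}

\subsection{The doubling of variables argument}

Theorem \ref{thm1} follows by scaling from an estimate at a single scale.

\begin{lem}\label{lem:key}
Let $0<\gamma<\frac\sigma2$. There are $K,\kappa_0>0$, and for each $\kappa\in(0,\kappa_0]$ there are $R\ge1$ and $H_0>0$, with the following property. Assume \ref{A1}--\ref{A3} with $\Omega=B_R$ and $H\le H_0$. If
\[
|u(x)|\le\jp x^\gamma\ \text{ in }\R^d\qquad\text{and}\qquad|\I[u]|\le\kappa\ \text{ in }B_R,
\]
then
\begin{equation}\label{eq:osc}
\osc_{\bar B_\rho}u\le2K\rho^{\frac\sigma2}+9\kappa\qquad\text{for }0<\rho\le\tfrac12.
\end{equation}
The constants depend only on $\lambda,\Lambda,\theta$, a positive lower bound for $\frac\sigma2-\gamma$, and, in the case of $R$ and $H_0$, on $\kappa$.
\end{lem}

\begin{proof}
Let $p=\gamma+\frac\sigma2$ and $s=\theta\sigma$. Then $2\gamma<p<\sigma$ and $0<s\le\frac\sigma2<p$. Put
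\[
\tau=\frac12\sqrt{\frac\lambda\Lambda},\qquad c_0=\frac{\lambda\tau^2s^2}{144}.
\]
Fix $K\ge3$ such that $c_0K^2>5+12C_p$, and $\kappa_0\in(0,1)$ such that $6\kappa_0^{1-2\gamma/\sigma}\le\frac14$. For $\kappa\le\kappa_0$, let
\[
R_0=(3/\kappa)^{2/\sigma},\qquad R=3R_0,\qquad H_0^\sigma=\frac{c_0\kappa^2}{4C_p}.
\]
On $\R^d\times\R^d$ we define
\[
\Phi(x,y)=g(u(x))-u(y)-\varphi(|x-y|)-3\kappa\jp y^p,
\]
where
\[
g(t)=t+\kappa t^2\qquad\text{and}\qquad\varphi(r)=Kr^{\frac\sigma2}+\kappa r^s+2\kappa r^p.
\]
It is enough to show that $\Phi\le0$. Indeed, for $x,y\in\bar B_\rho$ this gives $u(x)-u(y)\le\varphi(2\rho)+6\kappa$, and \eqref{eq:osc} follows. We assume that $\sup\Phi>0$ and look for a contradiction.

\medskip\noindent
\textbf{Step 1: The maximum point.} Let $\Phi(x,y)>0$ and $r=|x-y|$. Since $\jp x\le\jp y+r$, we have $u(x)^2\le\jp x^p\le2\jp y^p+2r^p$. Therefore
\[
Kr^{\frac\sigma2}+\kappa\jp y^p<u(x)-u(y)\le2\jp y^\gamma+r^\gamma.
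\]
The first inequality shows that $r>0$. If $r>\jp y$, then the right hand side is at most $3r^{\sigma/2}$, which contradicts $K\ge3$. So $r\le\jp y$ and $\kappa\jp y^p<3\jp y^\gamma$. It follows that
\[
\jp y<R_0,\qquad\jp x<2R_0,\qquad\kappa|u(x)|\le2\kappa R_0^\gamma\le6\kappa^{1-2\gamma/\sigma}\le\tfrac14.
\]
Since $u$ is continuous in $B_R$, the function $\Phi$ attains its global maximum at some $(x_0,y_0)\in B_R\times B_R$. From now on we write
\[
D=x_0-y_0,\qquad r=|D|>0,\qquad e=D/r,\qquad a=u(x_0).
\]
By the last bound above, $\frac12\le g'(a)\le\frac32$.

The inequality $\Phi(x_0,\cdot)\le\Phi(x_0,y_0)$ provides a smooth function touching $u$ from below at $y_0$. The inequality $\Phi(\cdot,y_0)\le\Phi(x_0,y_0)$ and the continuity of $u$ give, for $x$ near $x_0$,
\[
u(x)\le g^{-1}\big(g(a)+\varphi(|x-y_0|)-\varphi(r)\big),
\]
where $g^{-1}$ is the smooth increasing inverse of $g$ near $a$. Equality holds at $x_0$, so Lemma \ref{lem:select} applies with $K_0=\kappa$. For small $\epsilon$, let $(\alpha,\beta)$ be the pair it provides. We drop these indices, and write $\eta_1=\eta(x_0,z)$ and $\eta_2=\eta(y_0,z)$. We will bound
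\[
\Gamma_\epsilon:=\int_{|z|>\epsilon}\Big[\big(u(x_0+\eta_1)-a\big)^2+\big(u(x_0-\eta_1)-a\big)^2\Big]\nu(dz)
\]
from above and below, uniformly in $\alpha$ and $\beta$.

\medskip\noindent
\textbf{Step 2: Both variables jump.} Add the two inequalities $\Phi(x_0\pm\eta_1,y_0\pm\eta_2)\le\Phi(x_0,y_0)$, and use the identity $g(b)-g(a)=g'(a)(b-a)+\kappa(b-a)^2$. The result is
\begin{align*}
&g'(a)\,\delta^2u(x_0,\eta_1)+\kappa\sum_\pm\big(u(x_0\pm\eta_1)-a\big)^2-\delta^2u(y_0,\eta_2)\\
&\qquad\le\delta^2[\varphi(|\cdot|)](D,\eta_1-\eta_2)+3\kappa\,\delta^2\jp\cdot^p(y_0,\eta_2)\\
&\qquad\le2\varphi(r)\,\omega_p\big(H_0r^{\theta-1}|z|\big)+6\kappa\,\omega_p(|z|).
\end{align*}
The last line follows from Lemma \ref{lem:omega}(a), applied to each power in $\varphi$, together with \ref{A2} and \ref{A3}. We integrate over $|z|>\epsilon$. By Lemmas \ref{lem:omega}(b) and \ref{lem:select},
\[
\kappa\Gamma_\epsilon\le\tfrac52\kappa+o_\epsilon(1)+2C_pH_0^\sigma\,\varphi(r)\,r^{s-\sigma}+6C_p\kappa.
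\]
Now we use $\kappa r^s\le\varphi(r)$ and the definition of $H_0$, and obtain
\begin{equation}\label{eq:upper}
\Gamma_\epsilon\le\tfrac52+6C_p+\tfrac12c_0\,\varphi(r)^2r^{-\sigma}+o_\epsilon(1).
\end{equation}

\medskip\noindent
\textbf{Step 3: Only one variable jumps.} For any $w\in\R^d$, the convexity of $g$ and the inequality $\Phi(x_0-w,y_0)\le\Phi(x_0,y_0)$ give
\begin{equation}\label{eq:drop}
g'(a)\big(a-u(x_0-w)\big)\ge g(a)-g\big(u(x_0-w)\big)\ge\varphi(r)-\varphi(|D-w|).
\end{equation}
Let $|z|\le\tau r$, and take $w=\pm\eta_1$ with the sign chosen so that $e\cdot w\ge0$. Since $\tau\le\frac12$ and $\sqrt{1+t}\le1+\frac t2$,
\[
\frac r2\le|D-w|\le r-|e\cdot\eta_1|+\frac{|z|^2}{2r}.
\]
All exponents in $\varphi$ lie in $[s,2]$. For $t\in[\frac r2,r]$ we therefore have
\[
\varphi'(t)\ge\frac{s\,\varphi(t)}t\ge\frac{s\,\varphi(r)}{4r}.
\]
Combining this with \eqref{eq:drop} and $g'(a)\le\frac32$, we find that
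\[
|u(x_0-w)-a|\ge\frac{s\,\varphi(r)}{6r}\Big(|e\cdot\eta_1|-\frac{|z|^2}{2r}\Big)^+.
\]
For $A,B\ge0$ we have $((A-B)^+)^2\ge\frac12A^2-B^2$. By \ref{A1}, \ref{A2} and the choice of $\tau$,
\[
\int_{\epsilon<|z|\le\tau r}\Big(\frac12(e\cdot\eta_1)^2-\frac{|z|^4}{4r^2}\Big)\nu(dz)
\ge\Big(\frac\lambda2-\frac{\tau^2\Lambda}4\Big)(\tau r)^{2-\sigma}-\frac\Lambda2\epsilon^{2-\sigma}
\ge\frac\lambda4\tau^2r^{2-\sigma}
\]
when $\epsilon$ is small. Hence
\begin{equation}\label{eq:lower}
\Gamma_\epsilon\ge c_0\,\varphi(r)^2r^{-\sigma}.
\end{equation}

\medskip\noindent
\textbf{Conclusion:} Combine \eqref{eq:upper} with \eqref{eq:lower} and let $\epsilon\to0$. Since $\varphi(r)\ge Kr^{\sigma/2}$, we get
\[
\tfrac12c_0K^2\le\tfrac12c_0\,\varphi(r)^2r^{-\sigma}\le\tfrac52+6C_p.
\]
This contradicts the choice of $K$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

We first record how the problem scales. For $r,A>0$ and $\bar x\in\R^d$, let
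\[
v(x)=\frac{u(\bar x+rx)-\text{const}}A,\qquad
\tilde\eta^{\ab}(x,z)=\frac1r\,\eta^{\ab}(\bar x+rx,rz),\qquad
\tilde\nu^{\ab}(E)=r^\sigma\nu^{\ab}(rE).
\]
The new coefficients satisfy \ref{A1}--\ref{A3} on $(\Omega-\bar x)/r$, with the same $\lambda,\Lambda,\theta$ and with $H$ replaced by $Hr^\theta$. If $\tilde\I$ is the corresponding operator, then $|\I[u]|\le K_0$ becomes $|\tilde\I[v]|\le r^\sigma K_0/A$.

\medskip\noindent
(a) We may assume that $\|u\|_0+K_0\le1$. Take $K$ and $\kappa_0$ from Lemma \ref{lem:key}. Choose $\rho\in(0,\frac12]$ with $4K\rho^{\frac\sigma2-\gamma}\le1$, and let $\kappa=\min(\kappa_0,\rho/18)$. The right hand side of \eqref{eq:osc} is then at most $\rho^\gamma$. With the corresponding $R$ and $H_0$, choose $r_0>0$ such that $Rr_0\le\frac12$ and $Hr_0^\theta\le H_0$. Set
\[
N=\max\Big(\frac2{\rho r_0},\frac1\kappa\Big).
\]
Fix $\bar x\in B_{1/2}$. We claim that for all $k\ge1$,
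\begin{equation}\label{eq:ind}
\osc_{\bar B_r(\bar x)}u\le Nr^\gamma\qquad\text{for all } r\ge\rho^kr_0.
\end{equation}
For $k=1$ this holds because $\osc u\le2$. Assume \eqref{eq:ind} for some $k$, let $r\in[\rho^kr_0,\rho^{k-1}r_0]$, and put
\[
v(x)=\frac{u(\bar x+rx)-u(\bar x)}{Nr^\gamma}.
\]
Then $|v(x)|\le\max(1,|x|)^\gamma\le\jp x^\gamma$, and $|\tilde\I[v]|\le r^{\sigma-\gamma}/N\le\kappa$ in $B_R$. Lemma \ref{lem:key} gives $\osc_{\bar B_\rho}v\le\rho^\gamma$, which is the bound in \eqref{eq:ind} at radius $\rho r$. These radii cover $[\rho^{k+1}r_0,\rho^kr_0]$. The claim follows by induction, and it implies \eqref{eq:holder}.

\medskip\noindent
(b) For $t\ge1$, the function $v(x)=u(tx)/(Ct^\gamma)$ satisfies the hypotheses of Lemma \ref{lem:key} for every $\kappa\le\kappa_0$. Letting $\kappa\to0$ in \eqref{eq:osc}, we get
\[
\osc_{\bar B_r}u\le2KC\,t^\gamma\Big(\frac rt\Big)^{\frac\sigma2}\qquad\text{for } t\ge\max(1,2r).
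\]
The right hand side tends to $0$ as $t\to\infty$. \qed

\subsection{Proof of Theorem \ref{thm2}}

Assume again that $\|u\|_0+K_0\le1$, and fix $\bar x\in B_{1/2}$. For large $K$ we set
\[
\Phi(x,y)=u(x)-u(y)-K|x-y|^\gamma-32|x-\bar x|^2.
\]
If $\Phi\le0$, then $u(\bar x)-u(y)\le K|\bar x-y|^\gamma$ for all $y$, and the theorem follows. Suppose that $\sup\Phi>0$. Wherever $\Phi>0$, we have $|x-\bar x|<\frac14$ and $0<|x-y|<(2/K)^{1/\gamma}$. For large $K$, the global maximum is therefore attained at some $(x_0,y_0)\in B_{7/8}\times B_{7/8}$.

Write $D=x_0-y_0$, $r=|D|>0$ and $e=D/r$. Note that $r$ is as small as we like when $K$ is large. Lemma \ref{lem:select} applies. For small $\epsilon$ we take the pair $(\alpha,\beta)$ it provides and drop the indices. For $\xi\in S$ let $a=\eta(x_0,\xi)$ and $b=\eta(y_0,\xi)$, so that $|a|\le1$ and $|a-b|\le Hr^\theta$. Define
\[
\mathcal D_\xi(t,t')=\Phi(x_0,y_0)-\Phi(x_0+ta,y_0+t'b)\ge0\qquad\text{for } t,t'\in\R,
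\]
and
\[
J_\epsilon=\int_S\int_{\epsilon<|t|\le1}\mathcal D_\xi(t,t)\,\frac{dt}{|t|^{1+\sigma}}\,\mu(d\xi).
\]
Below, $c$ and $C$ denote positive constants that depend only on $\sigma,\gamma,\lambda,\Lambda,\theta,H$.

\medskip\noindent
\textbf{Step 1: Equal jumps.} By the definition of $\Phi$,
\[
\mathcal D_\xi(t,t)+\mathcal D_\xi(-t,-t)=\delta^2u(y_0,tb)-\delta^2u(x_0,ta)+K\delta^2|\cdot|^\gamma\big(D,t(a-b)\big)+64t^2|a|^2.
\]
Fix $\sigma'\in(\sigma,2]$ with $\vartheta:=\sigma-(1-\theta)\sigma'>0$. Since $\gamma\le\sigma'\le2$, we have $\omega_\gamma(t)\le t^{\sigma'}$. By Lemma \ref{lem:omega}(a), the third term is then at most $2Kr^\gamma(Hr^{\theta-1}|t|)^{\sigma'}$.

We integrate over $\epsilon<t\le1$ and $\xi\in S$. By \ref{A1}, $\mu(S)\le(2-\sigma)\Lambda$, and the jumps with $|z|>1$ contribute at most $4\Lambda$ to each of the two integrals in Lemma \ref{lem:select}. Hence
\begin{equation}\label{eq:Jup}
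J_\epsilon\le2+72\Lambda+o_\epsilon(1)+CKr^{\gamma-\sigma+\vartheta}.
\end{equation}

\medskip\noindent
\textbf{Step 2: A cycle of unequal jumps.} Let $c_1^2=\lambda/(2\Lambda)$ and $S'=\{\xi\in S:|e\cdot a|\ge c_1\}$. By \ref{A2} and \ref{A4},
\[
(2-\sigma)\lambda\le\int_S(e\cdot a)^2\mu(d\xi)\le\mu(S')+c_1^2\mu(S),
\]
so $\mu(S')\ge\frac12(2-\sigma)\lambda$. Since $\gamma<1$, we can fix an integer $N$ such that
\[
(N+1)-N(1-c_1^2)^{\gamma/2}-(N+1)^\gamma\ge2.
\]
For $\xi\in S'$, put $\ell=-c_1r\operatorname{sgn}(e\cdot a)$. Then
\begin{equation}\label{eq:steps}
|D+\ell a|^2\le(1-c_1^2)r^2\qquad\text{and}\qquad|D-N\ell a|\le(N+1)r.
\end{equation}
Given $t\in\ell\cdot[1,2)$, let $t_j=t+j\ell$ for $0\le j\le N$, and close the cycle by setting $t_{N+1}=t_0$. Since $\mathcal D_\xi\ge0$,
\begin{align*}
\sum_{j=0}^N\mathcal D_\xi(t_j,t_j)&\ge\sum_{j=0}^N\Big[\mathcal D_\xi(t_j,t_j)-\mathcal D_\xi(t_{j+1},t_j)\Big]\\
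&=K\sum_{j=0}^N\Big[\big|D+t_j(a-b)\big|^\gamma-\big|D+t_j(a-b)+(t_{j+1}-t_j)a\big|^\gamma\Big].
\end{align*}
In the equality, all terms containing $u$ or $\bar x$ have cancelled around the cycle.

We have $|t_j(a-b)|\le(N+2)Hr^{1+\theta}$, and $\big||A+w|^\gamma-|A|^\gamma\big|\le|w|^\gamma$ for all vectors $A,w$. Deleting the vectors $t_j(a-b)$ therefore changes the last sum by at most $Cr^{\gamma+\theta\gamma}$. By \eqref{eq:steps} and the choice of $N$, for small $r$ we get
\[
\sum_{j=0}^N\mathcal D_\xi(t_j,t_j)\ge Kr^\gamma\big(2-Cr^{\theta\gamma}\big)\ge Kr^\gamma.
\]
As $t$ runs through $\ell\cdot[1,2)$, the points $t_0,\dots,t_N$ cover $\ell\cdot[1,N+2)$ exactly once. This interval lies in $\{\epsilon<|t|\le1\}$ when $r$ is small and $\epsilon<c_1r$. Consequently
\begin{equation}\label{eq:Jlow}
J_\epsilon\ge\mu(S')\cdot c_1r\cdot\frac{Kr^\gamma}{\big((N+2)c_1r\big)^{1+\sigma}}\ge cKr^{\gamma-\sigma}.
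\end{equation}

\medskip\noindent
\textbf{Conclusion:} For large $K$, $r$ is so small that the last term in \eqref{eq:Jup} is at most half of the right hand side of \eqref{eq:Jlow}. Let $\epsilon\to0$. Since $\gamma\le\sigma$ and $r\le1$,
\[
\tfrac c2K\le\tfrac c2Kr^{\gamma-\sigma}\le2+72\Lambda.
\]
This fails once $K$ exceeds a constant depending only on the data. \qed

\section{On equations with measurable coefficients}\label{sec:counter}

The proofs above compare the jumps at $x_0$ with the jumps at $y_0$, and this requires some continuity in $x$. For kernels comparable to that of the fractional Laplacian, no such continuity is needed \cite{CS}. We now show that the general class is different.

\begin{thm}\label{thm3}
Let $d\ge1$ and $\sigma\in(0,2)$. There are constants $0<\lambda\le\Lambda$, smooth functions $u_n:\R^d\to[-3,3]$, and measures $\nu_{n,x}$ on $\R^d\setminus\{0\}$, for $n\ge1$ and $x\in B_1$, with the following properties. Each $\nu_{n,x}$ satisfies \ref{A1} and \ref{A2} with $\eta(x,z)=z$,
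\[
\int\delta^2u_n(x,z)\,\nu_{n,x}(dz)=0\qquad\text{for all } x\in B_1,
\]
and
\[
\liminf_{n\to\infty}\ \osc_{B_r}u_n\ge2\qquad\text{for every } r>0.
\]
\end{thm}

The idea is to store one bit in many digits of $x$, written in a large base $q$. An atomic jump can repair one digit without disturbing the finer ones. A process that keeps repairing its digits remembers the bit for a long time, so nearby starting points can have very different futures.

\begin{proof}
We work in dimension one until the last step.

\medskip\noindent
\textbf{Step 1: Two kinds of digits.} The sets $S_+=\{0,1,3,4\}$ and $S_-=\{2,5,6,7,8\}$ are disjoint. Each of them satisfies $S_\pm+S_\pm=\Z/9\Z$. Let $E_\pm\subset\R$ be the union of the intervals $\frac19[i+\frac18,i+\frac78]$ over all integers $i$ whose residue modulo $9$ is in $S_\pm$. Fix a smooth $1$-periodic function $h$ with $|h|\le1$ and $h=\pm1$ on $E_\pm$. Let $q\ge72$ be an integer, to be chosen large in Step 2.

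We claim that for every $y\in\R$ there is $l\in\{1,\dots,q\}$ such that both $y+\frac lq$ and $y-\frac lq$ are interior points of $E_+$. Write $18y=i+i'+2t$, with $t\in[\frac14,\frac34]$ and integers $i,i'$ whose residues are in $S_+$. Then $y$ is the midpoint of $\frac19(i+t)$ and $\frac19(i'+t)$, and both points are at distance at least $\frac1{72}$ from $\R\setminus E_+$. Rounding half their difference to a multiple of $\frac1q$, and reducing it modulo $1$, proves the claim. The same argument applies to $E_-$.

By a partition of unity, there are smooth $1$-periodic functions $\zeta_1,\dots,\zeta_q\ge0$ such that $\sum_l\zeta_l\le1$, with equality on $\{h\le\frac12\}$, and
\begin{equation}\label{eq:zeta}
\zeta_l(y)\ne0\quad\Longrightarrow\quad h(y)<\tfrac34\ \text{ and }\ h\big(y+\tfrac lq\big)=h\big(y-\tfrac lq\big)=1.
\end{equation}
Define the operators
\[
L_0v(x)=\sum_{i\in\Z}q^{i\sigma}\delta^2v(x,q^{-i}),\qquad
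L_+v(x)=\sum_{k=0}^{n-1}q^{k\sigma}\sum_{l=1}^q\zeta_l(q^kx)\,\delta^2v(x,lq^{-k-1}).
\]

\medskip\noindent
\textbf{Step 2: A barrier.} Let
\[
G=q^{-4h},\qquad P_j(x)=\prod_{k=0}^{j-1}G(q^kx),\qquad Q_j=q^{j\sigma}P_j,\qquad V_+=\sum_{j=0}^nP_j,
\]
with $P_0=1$. We show that if $q$ is large, depending only on $\sigma$ and $h$, then for all $n$,
\begin{equation}\label{eq:barrier}
(L_0+L_+)V_+\le1\qquad\text{in }\R.
\end{equation}

With $C$ depending only on $h$, we have $|(\ln P_j)'|\le Cq^{j-1}\ln q$ and $|(\ln P_j)''|\le Cq^{2j-2}\ln q$. For large $q$ and $|w|\le q^{-j}$, it follows that
\begin{equation}\label{eq:Pj}
P_j(x+w)\le2P_j(x)\qquad\text{and}\qquad|\delta^2P_j(x,w)|\le\varepsilon_q(q^jw)^2P_j(x),
\end{equation}
where $\varepsilon_q=Cq^{-2}(\ln q)^2$. Since $0<\sigma<2$, we may fix $q$ so that in addition
\[
q^\sigma\ge2,\qquad q^{\sigma-2}\le\tfrac12,\qquad10\varepsilon_q\le q^{-\sigma}.
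\]

Consider first $L_0P_j$. The terms with $i<0$ vanish by periodicity. By \eqref{eq:Pj}, the terms with $i\ge j$ add up to at most $2\varepsilon_qQ_j$. If $0\le i<j$, then $P_j/P_i$ has period $q^{-i}$, and \eqref{eq:Pj} for $P_i$ gives $|\delta^2P_j(x,q^{-i})|\le\varepsilon_qP_j(x)$. These terms add up to at most $\varepsilon_qQ_j$. Thus
\[
L_0P_j\le3\varepsilon_qQ_j.
\]

Next consider $L_+P_j$. By \eqref{eq:Pj}, the terms with $k\ge j$ add up to at most $2\varepsilon_qQ_j$. Now let $k<j$, $\zeta_l(q^kx)\ne0$ and $w=\pm lq^{-k-1}$. The shift by $w$ acts on the factors of $P_j$ as follows:
\begin{itemize}
\item the factors with index greater than $k$ do not change;
\item the product $P_k$ of the factors with index less than $k$ at most doubles, by \eqref{eq:Pj};
\item the factor with index $k$ drops from at least $q^{-3}$ to $q^{-4}$, by \eqref{eq:zeta}.
\end{itemize}
So $P_j(x+w)\le\frac12P_j(x)$ for both signs, and $\delta^2P_j(x,w)\le-P_j(x)$. Of these negative terms we keep only those with $j=k+1$ and $k\in Z(x):=\{0\le k<n:h(q^kx)\le\frac12\}$. This gives
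\begin{equation}\label{eq:LV}
(L_0+L_+)V_+\le5\varepsilon_q\sum_{j=0}^nQ_j-q^{-\sigma}\sum_{k\in Z(x)}Q_{k+1}.
\end{equation}
If $0\le k<n$ and $k\notin Z(x)$, then $Q_{k+1}\le q^{\sigma-2}Q_k\le\frac12Q_k$. Since $Q_0=1$, we get
\[
\sum_{j=0}^nQ_j\le2+2\sum_{k\in Z(x)}Q_{k+1}.
\]
The right hand side of \eqref{eq:LV} is therefore at most $10\varepsilon_q\le1$, and \eqref{eq:barrier} is proved.

Repeating the construction with $-h$ and $E_-$ in place of $h$ and $E_+$, we obtain $L_-$ and $V_-=\sum_{j=0}^nP_j^{-1}$ such that $(L_0+L_-)V_-\le1$.

\medskip\noindent
\textbf{Step 3: A periodic solution.} Since $V_++V_-\ge2(n+1)$, the closed periodic sets $F_\pm=\{V_\pm\le n\}$ are disjoint. Take a smooth $1$-periodic $\chi:\R\to[0,1]$ with $\chi=1$ on $F_+$ and $\chi=0$ on $F_-$. Put
\[
L=L_0+\chi L_++(1-\chi)L_-.
\]
We claim that there is a smooth $1$-periodic solution $v_n$ of
\[
v_n-Lv_n=2\chi-1.
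\]
The symbol of $-L_0$ is comparable to $|\xi|^\sigma$, so $(1-L_0)^{-1}$ gains $\sigma$ derivatives on the Sobolev spaces of $\R/\Z$. The operator $L-L_0$ is a finite sum of translations with smooth coefficients, so it is bounded on each of these spaces. Hence the Fredholm alternative applies, and $L^2$ solutions are smooth. The maximum principle gives uniqueness, and thus existence. It also gives $|v_n|\le1$, so $|Lv_n|\le2$.

Next we show that
\begin{equation}\label{eq:cmp}
1-v_n\le\tfrac2n(V_++1)\qquad\text{and}\qquad1+v_n\le\tfrac2n(V_-+1).
\end{equation}
Suppose that $1-v_n-\frac2n(V_++1)$ has a positive maximum at $x$. Since $1-v_n\le2$, we have $V_+(x)<n$, so $\chi(x)=1$. At this point the equation and \eqref{eq:barrier} give
\[
1-v_n=L(1-v_n)\le\tfrac2nLV_+\le\tfrac2n,
\]
which contradicts the positivity of the maximum. The second inequality is proved in the same way.

The intervals in $E_\pm$ have length $\frac1{12}$, so we can choose $y_\pm\in E_\pm\cap[0,1]$ with $(q-1)y_\pm\in\Z$. Then $q^ky_\pm\equiv y_\pm$ modulo $1$ for all $k\ge0$. Fix $k_0\ge1$ and let $x_\pm=q^{-k_0}y_\pm$. In the products defining $V_\pm(x_\pm)$, the factors with index $k<k_0$ are at most $q^4$, and all the others equal $q^{-4}$. So $V_\pm(x_\pm)\le3q^{4k_0}$ for all $n$. By \eqref{eq:cmp}, $v_n(x_\pm)\to\pm1$, and hence
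\begin{equation}\label{eq:nomod}
\lim_{n\to\infty}\ \osc_{[0,q^{-k_0}]}v_n=2\qquad\text{for every } k_0\ge1.
\end{equation}

\medskip\noindent
\textbf{Conclusion:} Let $\psi_0,\psi_1,\psi_2$ be smooth even functions with values in $[0,1]$ and disjoint compact supports. We require that they equal $1$ on $\{|x|\le2\}$, $\{5\le|x|\le7\}$ and $\{9\le|x|\le11\}$, respectively. Set
\[
u_n=\psi_0v_n+3\psi_1-3\psi_2.
\]
Let $|x|<1$. The jumps of $L$ of length at most $1$ do not distinguish $u_n$ from $v_n$, and the longer jumps have total mass at most $1$. Hence $|Lu_n(x)|\le10$. We also have $\delta^2u_n(x,6)\ge4$ and $\delta^2u_n(x,10)\le-4$. Adding to the measure of $L$ one atom of mass at most $\frac52$, at $z=6$ or at $z=10$, we obtain a measure $\nu_{n,x}$ with $\int\delta^2u_n(x,z)\,\nu_{n,x}(dz)=0$.

This measure has mass at least $q^{i\sigma}$ at the point $q^{-i}$ for each $i\in\Z$, which gives \ref{A2} with $\lambda=q^{-2}$. The operators $\chi L_+$ and $(1-\chi)L_-$ together add, for each $k$, a mass of at most $q^{k\sigma}$ located in $[q^{-k-1},q^{-k}]$. So \ref{A1} holds with $\Lambda$ depending only on $q$ and $\sigma$. Together with \eqref{eq:nomod}, this proves the theorem for $d=1$.

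For $d\ge2$, regard $u_n$ as a function of $x_1$. Place the measure just constructed on the first coordinate axis, and add $t^{-1-\sigma}dt$ on the positive half of each of the other axes. The new jumps do not change $u_n$, and \ref{A1} and \ref{A2} hold with constants independent of $n$ and $x$.
\end{proof}

\begin{rem}
(a) Let $\mathcal M^\pm$ be the extremal operators of the class defined by \ref{A1} and \ref{A2}, with the constants of Theorem \ref{thm3}. Then the inequalities $\mathcal M^-u\le0\le\mathcal M^+u$ imply no interior modulus of continuity. In particular, Theorem \ref{thm1} cannot be deduced from these inequalities alone.

\smallskip\noindent
(b) The measures in Theorem \ref{thm3} are not homogeneous. We do not know whether a Krylov--Safonov estimate holds for the smaller class of stable measures.
\end{rem}

\end{document}
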